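# Incremental Estimation via Gaussian Weights with Application to Nested Convex Body Chasing in Every Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work determines, up to logarithmic factors, how far an estimate must travel in order to remain consistent with a growing set of convex constraints. The problem is known as *nested convex body chasing*. For an arbitrary norm on $\mathbb R^n$, we characterize its optimal competitive ratio within a factor $O(\log^2 n)$. The answer is the least Gaussian width of the unit ball over the Euclidean norms that dominate the given norm. Our lower bound runs an *incremental* kernel recursion on a Gaussian state and needs only $n$ linear equations. Our upper bound adds a small *slack* to the constraints, which leaves only polynomially many significant updates. As a consequence, we disprove the conjecture of Bubeck, Klartag, Lee, Li, and Sellke that their bound is nearly tight in every normed space: its worst-case excess is $n^{1/4}$, up to logarithmic factors. Finally, the same width is shown to govern the non-nested problem over polynomial horizons.

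## 1 Introduction

An estimate that drives a physical system is expensive to revise, since each revision moves a set point or reallocates a resource. When measurements arrive one at a time, the estimate should therefore agree with the data while moving as little as possible. The price of a revision depends on the application. It may be the largest change of a coordinate, a matrix norm, or a combination of different norms on different subsystems.

### 1.1 Incremental estimation and convex body chasing

In *convex body chasing*, introduced by Friedman and Linial [11], convex sets are revealed in sequence and a point must be moved into each set before the next one is seen. The distance traveled is compared with the least distance achievable in hindsight, and the worst-case quotient is the *competitive ratio*. If the sets describe accumulating information on a static state, then they are *nested* [4]. Nested chasing is also a subroutine in online optimization with evolving constraints [15].

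Linear measurements are the simplest case. The incremental estimator of Pasqualetti, Carli, and Bullo [13] stores an estimate and a basis of the kernel of the equations processed so far, and it corrects the estimate only along that kernel. Noisy equations are handled by adding slack variables with a small weight $\varepsilon$. Movement is not considered in [13]. With orthonormal bases, however, the corrections are orthogonal and at most $n$ of them are nonzero, so that the estimator is $\sqrt n$-competitive in the Euclidean norm. We use the kernel recursion in our lower bound, and we find what replaces $\sqrt n$ for general norms and general convex constraints.

### 1.2 Related work on chasing and Gaussian factorizations

For arbitrary sequences, a finite ratio was first obtained in [7], and linear ratios in [3,16]. In particular, the ratio $n$ is achievable in every norm [16]. Christianson [8] has recently proved a lower bound $\Omega(n)$ in every norm, so that the order of the non-nested ratio does not depend on the norm.

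The nested ratio does depend on the norm. After [2,4], Bubeck, Klartag, Lee, Li, and Sellke [6] obtained the bound $O(\sqrt{nD\log n})$, where $D$ is the least range of a $1$-strongly convex function on the unit ball. They proved this bound tight up to a logarithmic factor for the $\ell_p$ norms, and they conjectured that it is nearly tight in a general normed space. For arbitrary norms, Papazov [12] proved a lower bound $\Omega(n^{1/6})$.

Several of our tools are borrowed. Our width parameter is, up to a constant, the factorization constant used for vector balancing by Dadush, Nikolov, Talwar, and Tomczak-Jaegermann [9]. Combining its optimality conditions with Pisier's inequality follows [9] and goes back to [10]. Steiner points, their concentration estimate, and padding by a small ball are used for chasing in [6]. The logarithmic Laplace transform of a convex body underlies the entropic barrier [5].

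### 1.3 Our contributions

We give three results. First, for every norm, with $\Lambda$ the width defined in (1) below, the optimal nested ratio lies between $c\Lambda/\log^{3/2}n$ and $C\Lambda\sqrt{\log n}$. The main new ingredient is a center of a convex set that is as stable as the Steiner point, and that cannot be cut off without an inverse polynomial amount of progress. Second, for non-nested sequences whose length is at least $n$ and polynomial in $n$, the ratio obeys the same bounds. Third, we exhibit a norm whose nested ratio is $O(\sqrt{n\log n})$ although $\sqrt{nD}=\Omega(n^{3/4})$. This refutes the conjecture of [6], and we show that no norm gives a larger exponent in the gap.

Section 2 fixes the notation and states the problems. Section 3 treats nested measurements, and Section 4 treats finite horizons. Section 5 presents the counterexample and some explicit ratios, and Section 6 concludes. Two proofs are deferred to the Appendix.

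## 2 Problem setup and preliminary notions

Let $n\ge2$, and let $\|\cdot\|$ be a norm on $\mathbb R^n$ with unit ball $\mathcal B$ and dual norm $\|h\|_*=\max_{x\in\mathcal B}h^{\mathsf T}x$. The Euclidean norm and its unit ball are $|\cdot|$ and $B_2$. The vector $g$ is standard Gaussian in $\mathbb R^n$, logarithms are natural, and $c,C$ denote positive universal constants.

A *measurement* is a nonempty closed convex set $S_t\subseteq\mathbb R^n$. An *estimator* starts at $x_0=0$ and selects $x_t\in S_t$ as a measurable function of $S_1,\dots,S_t$ and, possibly, of its own random bits. Let
$$
\mathrm{cost}=\sum_{t=1}^T\|x_t-x_{t-1}\|,\qquad
\mathrm{opt}=\min_{y_0=0,\ y_t\in S_t}\ \sum_{t=1}^T\|y_t-y_{t-1}\|.
$$
The estimator is $\rho$-competitive on a class of sequences if $\mathbb E[\mathrm{cost}]\le\rho\cdot\mathrm{opt}$ for each sequence in the class. We denote the infimum of the achievable values of $\rho$ by

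- $\rho_{\rm nest}$, for nested sequences $S_1\supseteq S_2\supseteq\cdots$ of any finite length;
- $\rho_{\rm lin}$, for sequences $S_t=\{x:h_i^{\mathsf T}x=z_i,\ i\le t\}$ of length at most $n$;
- $\rho_T$, for arbitrary sequences of length at most $T$.

Clearly $\rho_{\rm lin}\le\rho_{\rm nest}$, and $\rho_{\rm lin}\le\rho_T$ when $T\ge n$.

**Problem 1 (Nested measurements).** For every norm, determine $\rho_{\rm nest}$ up to a polylogarithmic factor, and design an estimator that attains it.

**Problem 2 (Finite horizon).** Do the same for $\rho_T$, when $T\ge n$ is polynomial in $n$.

Call a weight $W\in\mathbb R^{n\times n}$ *admissible* if $\|x\|\le|Wx|$ for all $x$. The *width* of the norm is
$$
\Lambda=\inf_{W\text{ admissible}}\ \mathbb E\|W^{\mathsf T}g\|_*
=\inf_{W\text{ admissible}}\ \mathbb E\max_{x\in\mathcal B}g^{\mathsf T}Wx. \tag{1}
$$
Neither $\Lambda$ nor the three ratios change under a linear change of coordinates.

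**Lemma 2.1 (Normalized coordinates).** *We have $\sqrt{2n/\pi}\le\Lambda\le n$. Moreover, there are coordinates in which, for all $x$ and $h$,*
$$
\mathbb E\|g\|_*=\Lambda,\qquad \|x\|\le|x|\le2n\|x\|,\qquad |h|\le\|h\|_*\le2n|h|. \tag{2}
$$

*Proof.* An admissible $W$ is invertible and $W\mathcal B\supseteq B_2$. Hence $\Lambda\ge\mathbb E|g|\ge n^{-1/2}\sum_i\mathbb E|g_i|=\sqrt{2n/\pi}$. John's theorem provides an admissible $W$ with $W\mathcal B\subseteq\sqrt nB_2$, so that $\Lambda\le n$.

For $x\in\mathcal B$ we have $\mathbb E\|W^{\mathsf T}g\|_*\ge\mathbb E|g^{\mathsf T}Wx|=\sqrt{2/\pi}\,|Wx|$. Thus the sublevel sets in (1) are compact and the infimum is attained. A minimizer satisfies $|Wx|\le\sqrt{\pi/2}\,\Lambda\|x\|\le2n\|x\|$. Take $Wx$ as the new coordinates. The bounds on $\|h\|_*$ follow by duality. ∎

We need three facts on Gaussian vectors. The first is integration by parts: $\mathbb E[\nabla f(g)]=\mathbb E[gf(g)]$ for every Lipschitz $f:\mathbb R^n\to\mathbb R$. The second is a form of the concentration estimate in [6,16].

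**Lemma 2.2 (Gaussian first moment).** *If $\Delta=\Delta(g)\ge0$ is square integrable and $r\ge0$, then*
$$
|\mathbb E[g\Delta]|\le r\,\mathbb E[\Delta]+e^{-r^2/4}\,(\mathbb E[\Delta^2])^{1/2}.
$$

*Proof.* For $|u|=1$, write $(u^{\mathsf T}g)\Delta\le r\Delta+(u^{\mathsf T}g-r)_+\Delta$. Then apply the Cauchy–Schwarz inequality and $\mathbb E(u^{\mathsf T}g-r)_+^2\le e^{-r^2/2}$. ∎

For the third fact, let $\kappa$ be the least constant such that every square integrable $f:\mathbb R^n\to\mathbb R^n$ satisfies
$$
\mathbb E\Big\|\sum_{i=1}^n g_i\,\mathbb E[g_if(g)]\Big\|^2\le\kappa^2\,\mathbb E\|f(g)\|^2. \tag{3}
$$

**Theorem 2.1 (Pisier's inequality [14, Chapter 2]).** *For every norm on $\mathbb R^n$, we have $\kappa\le C\log n$.*

## 3 Nearly optimal estimation from nested measurements

This section solves Problem 1. In Section 3.1 we use the kernel recursion to design linear measurements that are costly for every estimator. In Section 3.2 we use a slack to design an estimator for all nested sequences. Section 3.3 combines the two bounds.

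### 3.1 Hard linear measurements via incremental projections

Let $\xi(v)$ be the gradient of the dual norm at $v$. It exists almost everywhere, and it satisfies $\xi(v)\in\mathcal B$ and $v^{\mathsf T}\xi(v)=\|v\|_*$. The function $v\mapsto\mathbb E\|v+g\|_*$ is smooth and convex, with gradient $\mathbb E[\xi(v+g)]$. Differentiating the Gaussian density gives
$$
\nabla_v^2\,\mathbb E\|v+g\|_*=\mathbb E[\xi(v+g)g^{\mathsf T}]. \tag{4}
$$
Hence the matrix $M=\mathbb E[\xi(g)g^{\mathsf T}]$ is symmetric and positive semidefinite. Moreover,
$$
\operatorname{tr}M=\mathbb E\|g\|_*,\qquad \mathbb E\|Mg\|\le\kappa, \tag{5}
$$
where the inequality follows from (3) with $f=\xi$.

We take $Mg$ as the unknown state. Algorithm 1 carries the kernel of the previous equations as in [13], and it selects the measurement that is least determined on this kernel. Here $\operatorname{Basis}$ returns an orthonormal basis.

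> **Algorithm 1** *Incremental measurement design*
>
> **Input:** $M$, and a sample of $g$.
>
> 1. Set $K_0:=I_n$.
> 2. For $t=1,\dots,n$:
>    - choose $h_t$ maximizing $|K_{t-1}^{\mathsf T}Mh|$ over $\|h\|_*\le1$, and call the maximum $\sigma_t$;
>    - reveal the equation $h_t^{\mathsf T}x=z_t$, where $z_t:=h_t^{\mathsf T}Mg$;
>    - set $K_t:=\operatorname{Basis}\big(K_{t-1}\operatorname{Ker}(h_t^{\mathsf T}MK_{t-1})\big)$.

Notice that $h_t$, $\sigma_t$, and $K_t$ do not depend on $g$. By induction, $P_t=K_tK_t^{\mathsf T}$ is the orthogonal projector onto the common kernel of $h_1^{\mathsf T}M,\dots,h_t^{\mathsf T}M$. Its rank is at least $n-t$.

**Lemma 3.1 (Cost of the innovations).** *In any coordinates, $\rho_{\rm lin}\ge\sqrt{2/\pi}\;\kappa^{-1}\sum_{t=1}^n\sigma_t$.*

*Proof.* The values $z_1,\dots,z_{t-1}$ are functions of $\hat g=(I-P_{t-1})g$, which is the minimum norm estimate of $g$ from those values. The remainder $P_{t-1}g$ is independent of $\hat g$ and of the random bits of the estimator. Since $h_t^{\mathsf T}x_t=z_t$ and $\|h_t\|_*\le1$,
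$$
\|x_t-x_{t-1}\|\ge\big|h_t^{\mathsf T}(M\hat g-x_{t-1})+h_t^{\mathsf T}MP_{t-1}g\big|.
$$
The second term is a centered Gaussian with standard deviation $\sigma_t$, independent of the first. By symmetry, the right-hand side has expectation at least $\sqrt{2/\pi}\,\sigma_t$. On the other hand, $Mg$ satisfies all the equations, so that $\mathbb E[\mathrm{opt}]\le\kappa$ by (5). Averaging the competitive inequality over $g$ proves the claim. ∎

The next lemma shows that, when the weight is optimal, a large innovation is always available.

**Lemma 3.2 (Optimality of the weight).** *In normalized coordinates, every positive semidefinite matrix $A$ satisfies*
$$
\operatorname{tr}(AM)\le\Lambda\max_{\|h\|_*\le1}h^{\mathsf T}Ah.
$$

*Proof.* Let $a$ denote the maximum. For small $\eta>0$, let $W=I-\eta A$ and $b=\max_{\|h\|_*\le1}|W^{-1}h|$. Since $h^{\mathsf T}x=(W^{-1}h)^{\mathsf T}Wx$, the weight $bW$ is admissible. Because $|h|\le\|h\|_*$, we have $b\le1+\eta a+O(\eta^2)$. By dominated convergence, $\mathbb E\|Wg\|_*=\Lambda-\eta\operatorname{tr}(AM)+o(\eta)$. Definition (1) yields
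$$
\Lambda\le\big(1+\eta a+O(\eta^2)\big)\big(\Lambda-\eta\operatorname{tr}(AM)+o(\eta)\big),
$$
and the claim follows as $\eta\to0^+$. ∎

**Theorem 3.1 (Lower bound).** *For every norm,*
$$
\rho_{\rm lin}\ge\frac{\Lambda}{2\kappa\sqrt{\pi(1+\log n)}}.
$$

*Proof.* Use normalized coordinates, and let $\mu_1\ge\dots\ge\mu_n\ge0$ be the eigenvalues of $M$. Their sum is $\Lambda$. Lemma 3.2 with $A=MP_{t-1}M$ gives
$$
\Lambda\sigma_t^2\ge\operatorname{tr}(P_{t-1}M^3)\ge\sum_{i=t}^n\mu_i^3,
$$
where the last step uses $\operatorname{rank}P_{t-1}\ge n-t+1$. For $1\le j\le n$ and $t=\lceil j/2\rceil$, the last sum is at least $(j/2)\mu_j^3$. Each $t$ arises from at most two values of $j$, so that
$$
2\sum_{t=1}^n\sigma_t\ge\frac1{\sqrt{2\Lambda}}\sum_{j=1}^n j^{1/2}\mu_j^{3/2}.
$$
By Hölder's inequality,
$$
\Lambda=\sum_{j=1}^n\mu_j\le\Big(\sum_{j=1}^n j^{1/2}\mu_j^{3/2}\Big)^{2/3}\Big(\sum_{j=1}^n\frac1j\Big)^{1/3}.
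$$
Hence $\sum_t\sigma_t\ge\Lambda/\big(2\sqrt{2(1+\log n)}\big)$, and Lemma 3.1 concludes the proof. ∎

**Remark 1 (Additive constants).** The state $Mg$ can be multiplied by an arbitrarily large number. Theorem 3.1 therefore remains valid if an additive constant is allowed in the competitive inequality.

### 3.2 Estimation via a small slack

We now use normalized coordinates, and we first assume that all measurements lie in $\mathcal B$. For a nonempty compact convex set $Q$ with support function $p_Q(v)=\max_{x\in Q}v^{\mathsf T}x$, the *Steiner point* is
$$
\operatorname{st}(Q)=\mathbb E[\nabla p_Q(g)]=\mathbb E[g\,p_Q(g)]\in Q.
$$
By Lemma 2.2, this point moves little more than $\mathbb E[p_Q(g)]$ decreases, provided that each decrease is not too small. The proviso matters, since exponentially many shallow cuts can move the Steiner point by $\Omega(n)$ inside the Euclidean ball [6]. We construct a center that shallow cuts cannot remove.

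Let $\varepsilon=n^{-4}$. For a measurement $S\subseteq\mathcal B$, the set
$$
S^\varepsilon=\{x+\varepsilon u:x\in S,\ |u|\le1\}\subseteq2\mathcal B
$$
is the constraint relaxed by a slack of weight $\varepsilon$. Let $\nu_{S,v}$ be the probability measure on $S^\varepsilon$ with density proportional to $e^{nv^{\mathsf T}x}$, and define
$$
F_S(v)=\frac1n\log\left(\frac1{\operatorname{vol}(\varepsilon B_2)}\int_{S^\varepsilon}e^{nv^{\mathsf T}x}\,dx\right).
$$
The gradient $\nabla F_S(v)$ is the mean of $\nu_{S,v}$. The *potential* and the *center* of $S$ are
$$
\Phi(S)=\mathbb E[F_S(g)],\qquad s(S)=\mathbb E[\nabla F_S(g)]=\mathbb E[gF_S(g)]\in S^\varepsilon. \tag{6}
$$

**Lemma 3.3 (Progress and stability).** *Let $S'\subseteq S\subseteq\mathcal B$ be measurements. Then $0\le\Phi(S')\le\Phi(S)\le9\Lambda$. If, in addition, $s(S)\notin(S')^\varepsilon$, then*

1. *$\Phi(S)-\Phi(S')\ge1/(80n^3)$, and*
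2. *$|s(S)-s(S')|\le\big(1+2\sqrt{\log(640n^5)}\big)\big(\Phi(S)-\Phi(S')\big)$.*

*Proof.* See Appendix A.1. ∎

Algorithm 2 keeps a center for as long as it satisfies the relaxed constraint. Meanwhile, it meets the exact constraint inside the ball of radius $\varepsilon$ around that center.

> **Algorithm 2** *Estimation with slack*
>
> **Input:** measurements $\mathcal B\supseteq S_1\supseteq S_2\supseteq\cdots$.
>
> For $t=1,2,\dots$:
>
> 1. if $t=1$, or if $a\notin S_t^\varepsilon$, set $a:=s(S_t)$;
> 2. return $x_t:=\operatorname{st}\big(S_t\cap(a+\varepsilon B_2)\big)$.

After the first instruction we have $a\in S_t^\varepsilon$. Hence the set in the second instruction is nonempty, and $x_t\in S_t$.

**Theorem 3.2 (Upper bound).** *Algorithm 2 satisfies $\sum_{t\ge2}|x_t-x_{t-1}|\le C\Lambda\sqrt{\log n}$ for any number of measurements. Consequently, for every norm, a deterministic estimator is $O(\Lambda\sqrt{\log n})$-competitive on all nested sequences.*

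*Proof.* By Lemma 3.3, the center changes at most $720n^3\Lambda$ times, and the Euclidean lengths of these changes sum to $O(\Lambda\sqrt{\log n})$.

Consider a maximal interval of time with a fixed center $a$. Let $Q_0=a+\varepsilon B_2$, let $Q_1\supseteq\dots\supseteq Q_m$ be the sets used in the second instruction, and let $y\in Q_m$. Then $\operatorname{st}(Q_0)=a$. Since the support functions decrease,
$$
\sum_{i=1}^m|\operatorname{st}(Q_i)-\operatorname{st}(Q_{i-1})|
\le\mathbb E\big[|g|\,(p_{Q_0}(g)-p_{Q_m}(g))\big]
\le\mathbb E\big[|g|\,(\varepsilon|g|+g^{\mathsf T}(a-y))\big]=n\varepsilon.
$$
Returning to $a$ at the end of the interval costs at most $\varepsilon$. All the intervals together therefore contribute at most $(720n^3\Lambda+1)(n+1)\varepsilon=O(\Lambda)$. The first statement follows from the triangle inequality.

For general nested sequences we use the standard doubling argument [2,4]. At time $t$ the offline optimum is $r_t=\min_{x\in S_t}\|x\|$. Remain at the origin while $r_t=0$. While $2^{j-1}<r_t\le2^j$, with $j\in\mathbb Z$, run a fresh copy of Algorithm 2 on the sets $(2^{-j}S_t)\cap\mathcal B$, and multiply its outputs by $2^j$. The first move of this period costs at most $2\cdot2^j$. Since $\|\cdot\|\le|\cdot|$, the other moves cost at most $2^jC\Lambda\sqrt{\log n}$ in total. The values $2^j$ that occur sum to at most $4r_T$, which proves the second statement. ∎

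### 3.3 Characterization of the competitive ratio

**Corollary 3.1 (Nested ratio of every norm).** *For every norm on $\mathbb R^n$,*
$$
\frac{c\,\Lambda}{\log^{3/2}n}\le\rho_{\rm lin}\le\rho_{\rm nest}\le C\Lambda\sqrt{\log n}.
$$

*Proof.* Combine Theorems 2.1, 3.1, and 3.2. ∎

In particular, in every norm, arbitrarily many nested convex constraints are at most $O(\log^2n)$ times harder than $n$ consistent linear equations. By Lemma 2.1, every norm also satisfies $\rho_{\rm nest}\ge c\sqrt n/\log^{3/2}n$, which improves the exponent $1/6$ of [12] to the optimal exponent $1/2$.

**Remark 2 (Vector balancing).** Let $\beta$ be the least number such that every finite list of vectors with $\|h_i\|_*\le1$ admits signs with $\|\sum_i\pm h_i\|_*\le\beta$. It is shown in [9] that $c\Lambda/\log^{5/2}n\le\beta\le C\Lambda$. Hence the nested ratio of a norm equals the vector balancing constant of its dual, up to polylogarithmic factors. Our proofs do not rely on this result.

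## 4 A finite-horizon estimation technique

We now drop the assumption that the measurements are nested. Over an unlimited horizon the ratio is $\Theta(n)$ in every norm [8,16]. Over a polynomial horizon, instead, the width remains the relevant quantity. The estimator is the functional Steiner point of Sellke [16], with his uniform measure replaced by a truncated Gaussian in normalized coordinates.

For $\|v\|_*\le3/4$, let $\Psi_0(v)=0$ and
$$
\Psi_t(v)=\min_{y_0=0,\ y_i\in S_i}\Big(\sum_{i=1}^t\|y_i-y_{i-1}\|-v^{\mathsf T}y_t\Big).
$$
The objective is at least one quarter of the path length. Hence minimizers exist and are bounded uniformly in $v$, and $\Psi_t$ is concave and Lipschitz. For almost every $v$, the point $y_t(v)=-\nabla\Psi_t(v)$ is the endpoint of a minimizer, and so it belongs to $S_t$. Define
$$
\chi(g)=\min\{1,(3-\|g\|_*/\Lambda)_+\},\qquad
x_t=\frac{\mathbb E[\chi(g)\,y_t(g/(4\Lambda))]}{\mathbb E[\chi(g)]}. \tag{7}
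$$
The function $\chi$ vanishes unless $\|g/(4\Lambda)\|_*<3/4$. Thus $x_t$ is well defined, and $x_t\in S_t$ by convexity.

**Theorem 4.1 (Finite horizon).** *For every norm and every $T\ge n$,*
$$
\frac{c\,\Lambda}{\log^{3/2}n}\le\rho_T\le16\big(1+\Lambda+2\Lambda\sqrt{\log T}\big).
$$
*The upper bound is achieved by the estimator (7), which does not depend on $T$.*

*Proof.* See Appendix A.2. ∎

For $T$ polynomial in $n$ the two bounds differ by $O(\log^2n)$, which solves Problem 2.

## 5 Illustrative examples

### 5.1 A state with two subsystems

Let $D$ be the infimum of the numbers $d$ for which there is a differentiable $\phi:\mathbb R^n\to\mathbb R$ with $0\le\phi\le d$ on $\mathcal B$ and
$$
\phi(y)\ge\phi(x)+\nabla\phi(x)^{\mathsf T}(y-x)+\tfrac12\|y-x\|^2\quad\text{for all }x,y. \tag{8}
$$
Recall that [6] proves $\rho_{\rm nest}=O(\sqrt{nD\log n})$ and conjectures this bound to be nearly tight for every norm. Let $k=\lfloor\sqrt n\rfloor$, split the state as $x=(x',x'')\in\mathbb R^k\times\mathbb R^{n-k}$, and consider
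$$
\|x\|=\max\{\|x'\|_\infty,\ |x''|\}. \tag{9}
$$

**Theorem 5.1 (Excess of the strong convexity bound).** *For the norm (9),*
$$
\rho_{\rm nest}\le C\sqrt{n\log n}\qquad\text{and}\qquad\sqrt{nD}\ge c\,n^{3/4}.
$$
*Conversely, every norm satisfies $\sqrt{nD}\le C\,n^{1/4}(\log n)^{3/2}\rho_{\rm nest}$.*

*Proof.* For the norm (9) the identity is admissible, so that $\Lambda\le\mathbb E[\|g'\|_1+|g''|]\le2\sqrt n$. Theorem 3.2 gives the first bound. For $i\le k$, condition (8) implies $\max_\pm\phi(x\pm e_i)\ge\phi(x)+1/2$. Start at the origin and take such a step for each $i=1,\dots,k$. The final point lies in $\mathcal B$, and hence $D\ge k/2$.

For the converse we use Gaussian smoothing, as in [1]. In normalized coordinates, let $\psi(v)=\mathbb E\|v+g\|_*+|v|^2/2$. By (2) and (4),
$$
h^{\mathsf T}\nabla^2\psi(v)h\le\|h\|_*\,\mathbb E|h^{\mathsf T}g|+|h|^2\le2\|h\|_*^2.
$$
Since $\psi$ is strongly convex, its conjugate $\psi^*(x)=\sup_v(v^{\mathsf T}x-\psi(v))$ is finite and differentiable. For $v=\nabla\psi^*(x)$ we have $\nabla\psi(v)=x$, and therefore
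$$
\begin{aligned}
\psi^*(y)&\ge\sup_h\big((v+h)^{\mathsf T}y-\psi(v)-h^{\mathsf T}x-\|h\|_*^2\big)\\
&=\psi^*(x)+v^{\mathsf T}(y-x)+\tfrac14\|y-x\|^2.
\end{aligned}
$$
Because $\psi(0)=\Lambda$ and $\psi(v)\ge\|v\|_*$, we have $-\Lambda\le\psi^*\le0$ on $\mathcal B$. Thus $\phi=2(\psi^*+\Lambda)$ shows that $D\le2\Lambda$. By Lemma 2.1, $\sqrt{nD}\le(2\pi n)^{1/4}\Lambda$, and Corollary 3.1 concludes the proof. ∎

The bound of [6] multiplies the dimension of the large subsystem by the range $D$ of the small one. The widths of the two subsystems, instead, simply add.

### 5.2 Norms with symmetries

In the presence of enough symmetries, no optimization over weights is needed.

**Corollary 5.1 (Explicit ratio).** *Let the norm be invariant under a compact group of orthogonal matrices. Assume that the only symmetric matrices commuting with the group are the multiples of the identity. Let $b=\max_{|x|=1}\|x\|$ and $\Lambda_0=b\,\mathbb E\|g\|_*$. Then*
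$$
c\,\Lambda_0/\kappa\le\rho_{\rm lin}\le\rho_{\rm nest}\le C\Lambda_0\sqrt{\log n}.
$$

*Proof.* The weight $bI$ is admissible, so that $\Lambda\le\Lambda_0$ and the upper bound follows. For the lower bound, run Algorithm 1 in the given coordinates. The matrix $M$ commutes with the group, and hence $M=\Lambda_0I/(bn)$ by (5). Choose $h$ with $\|h\|_*=1$ and $|h|=b$. The average of $Uhh^{\mathsf T}U^{\mathsf T}$ over the group is $b^2I/n$. Thus some element $U$ satisfies $|P_{t-1}Uh|^2\ge b^2(n-t+1)/n$, and
$$
\sum_{t=1}^n\sigma_t\ge\frac{\Lambda_0}{n}\sum_{t=1}^n\sqrt{\frac{n-t+1}{n}}\ge\frac23\Lambda_0.
$$
Now apply Lemma 3.1. ∎

Table 1 lists some cases. The matrix rows use the standard fact that a Gaussian $m\times m$ matrix has expected spectral norm of order $\sqrt m$ and expected nuclear norm of order $m^{3/2}$.

**Table 1.** The nested ratio equals $\Lambda_0$ up to logarithmic factors.

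| Norm | $b$ | Order of $\Lambda_0$ |
|---|---|---|
| Sum of the $k$ largest absolute entries in $\mathbb R^n$ | $\sqrt k$ | $n/\sqrt k+\sqrt{k\log n}$ |
| Spectral norm on $m\times m$ matrices | $1$ | $m^{3/2}$ |
| Sum of the $k$ largest singular values | $\sqrt k$ | $m^{3/2}/\sqrt k$ |
| Nuclear norm | $\sqrt m$ | $m$ |

## 6 Conclusion

The competitive ratio of nested convex body chasing has been characterized in every normed space, within a factor $O(\log^2n)$, by a single Gaussian width. Linear equations generated by a kernel recursion are nearly the hardest instances, and an estimator with a small slack nearly matches them. The characterization extends to arbitrary sequences of polynomial length, and it disproves the conjectured tightness of the strong convexity bound. We have not determined the ratio up to a constant factor, and we have not analyzed the running time of our estimators.

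## APPENDIX

### A.1 Proof of Lemma 3.3

We first show that no marginal of a moderately tilted measure can concentrate, however thin the body is.

**Lemma A.1 (Bounded marginals).** *Let $L\subset\mathbb R^n$ be compact and convex with nonempty interior, and let $\ell$ be an affine function with $\ell(L)=[0,1]$. Let $X$ have density proportional to $e^{w^{\mathsf T}x}$ on $L$, and assume $w^{\mathsf T}(x-y)\le\omega$ for all $x,y\in L$. Then $\ell(X)$ has a density bounded by $2(n+\omega)$.*

*Proof.* The density $f(\theta)$ is proportional to the integral of $e^{w^{\mathsf T}x}$ over the slice $L_\theta=L\cap\{\ell=\theta\}$. Fix $\theta\in[0,1]$, and choose $y\in L$ such that $d=\ell(y)-\theta$ satisfies $|d|\ge1/2$. For $u\in[0,1)$, convexity gives $(1-u)L_\theta+uy\subseteq L_{\theta+ud}$. The map $x\mapsto(1-u)x+uy$ multiplies the volume of the slice by $(1-u)^{n-1}$, and it decreases $w^{\mathsf T}x$ by at most $u\omega$. Hence
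$$
f(\theta+ud)\ge(1-u)^{n-1}e^{-u\omega}f(\theta)\ge(1-u)^{n-1+\omega}f(\theta).
$$
Integration over $u$ gives $1\ge|d|f(\theta)/(n+\omega)$. ∎

*Proof of Lemma 3.3.* **Range of the potential.** For $y\in S$ we have $y+\varepsilon B_2\subseteq S^\varepsilon\subseteq2\mathcal B\subseteq4nB_2$. Jensen's inequality on the first set, and a comparison of volumes with the last, give
$$
v^{\mathsf T}y\le F_S(v)\le2\|v\|_*+\log(4n/\varepsilon)\le2\|v\|_*+7\Lambda. \tag{A-1}
$$
The last step uses $\log(4n^5)\le7\log n$ and $\log n\le(2/e)\sqrt n\le\Lambda$. Taking expectations yields $0\le\Phi(S)\le9\Lambda$, and the same holds for $S'$. Furthermore,
$$
\Delta(v):=F_S(v)-F_{S'}(v)=-\tfrac1n\log\nu_{S,v}\big((S')^\varepsilon\big)\ge0, \tag{A-2}
$$
so that $\delta:=\Phi(S)-\Phi(S')=\mathbb E[\Delta(g)]\ge0$.

**Statement 1.** Since $s(S)\notin(S')^\varepsilon$, there is an affine function $\ell$ with $\ell(S^\varepsilon)=[0,1]$ and $\ell<m$ on $(S')^\varepsilon$, where $m=\ell(s(S))$. Draw $g$, then draw $X$ from $\nu_{S,g}$, and let $Y=\ell(X)$. By (6), $\mathbb E[Y]=m$.

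Conditionally on $g$, Lemma A.1 applies with $w=ng$ and $\omega=4n\|g\|_*$. Averaging over $g$, the density of $Y$ is at most $2n+8n\Lambda\le10n^2$. Therefore
$$
\mathbb E|Y-m|\ge\int_0^{1/(20n^2)}(1-20n^2r)\,dr=\frac1{40n^2}.
$$
Since $Y-m\le1$ and $\mathbb E[Y-m]=0$,
$$
\mathbb P(Y>m)\ge\mathbb E(Y-m)_+=\tfrac12\mathbb E|Y-m|\ge\frac1{80n^2}.
$$
By (A-2) and the inequality $-\log(1-p)\ge p$, we have $\Delta(v)\ge\nu_{S,v}(\ell>m)/n$. Hence $\delta\ge1/(80n^3)$.

**Statement 2.** By (A-1), applied to $S$ and to $S'$, we have $\Delta(v)\le3\|v\|_*+7\Lambda$. From (2) and $\Lambda\le n$ we obtain
$$
(\mathbb E[\Delta(g)^2])^{1/2}\le6n^{3/2}+7n\le8n^2.
$$
By (6), $s(S)-s(S')=\mathbb E[g\Delta(g)]$. Lemma 2.2 with $r=2\sqrt{\log(640n^5)}$, together with Statement 1, gives
$$
|s(S)-s(S')|\le r\delta+\frac1{80n^3}\le(r+1)\delta.\qquad∎
$$

### A.2 Proof of Theorem 4.1

The lower bound follows from Corollary 3.1, because $\rho_T\ge\rho_{\rm lin}$.

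For the upper bound, let $\|v\|_*\le3/4$. Appending a step $d$ to a path changes the objective by $\|d\|-v^{\mathsf T}d\ge0$, so that $\Psi_t(v)\ge\Psi_{t-1}(v)$. An optimal offline path shows that $\Psi_T(v)\le2\,\mathrm{opt}$. Let $\Delta_t(g)=(\Psi_t-\Psi_{t-1})(g/(4\Lambda))$ if $\|g\|_*\le3\Lambda$, and $\Delta_t(g)=0$ otherwise. Then
$$
\Delta_t\ge0,\qquad\sum_{t=1}^T\Delta_t\le2\,\mathrm{opt}. \tag{A-3}
$$

The function $\chi(g)\Psi_t(g/(4\Lambda))$, extended by zero, is Lipschitz. Integrating it by parts and using (7) gives
$$
x_t-x_{t-1}=\frac{4\Lambda}{\mathbb E[\chi(g)]}\,\mathbb E\big[\Delta_t(g)\,\big(\nabla\chi(g)-\chi(g)g\big)\big].
$$
By Markov's inequality, $\mathbb E[\chi(g)]\ge\mathbb P(\|g\|_*\le2\Lambda)\ge1/2$. Almost everywhere, $\nabla\chi(g)$ equals either $0$ or $-\xi(g)/\Lambda$, and so $\|\nabla\chi(g)\|\le1/\Lambda$. We apply $\|\cdot\|\le|\cdot|$ and Lemma 2.2 to the function $\chi\Delta_t\le2\,\mathrm{opt}$. For every $r\ge0$, this yields
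$$
\|x_t-x_{t-1}\|\le8(1+\Lambda r)\,\mathbb E[\Delta_t]+16\Lambda\,e^{-r^2/4}\,\mathrm{opt}.
$$
Sum over $t$, use (A-3), and choose $r=2\sqrt{\log T}$. ∎

## References

[1] J. Abernethy, C. Lee, A. Sinha, and A. Tewari. Online linear optimization via smoothing. In *Conference on Learning Theory*, 2014.

[2] C. J. Argue, S. Bubeck, M. B. Cohen, A. Gupta, and Y. T. Lee. A nearly-linear bound for chasing nested convex bodies. In *ACM-SIAM Symposium on Discrete Algorithms*, 2019.

[3] C. J. Argue, A. Gupta, G. Guruganesh, and Z. Tang. Chasing convex bodies with linear competitive ratio. In *ACM-SIAM Symposium on Discrete Algorithms*, 2020.

[4] N. Bansal, M. Böhm, M. Eliáš, G. Koumoutsos, and S. W. Umboh. Nested convex bodies are chaseable. In *ACM-SIAM Symposium on Discrete Algorithms*, 2018.

[5] S. Bubeck and R. Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. In *Conference on Learning Theory*, 2015.

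[6] S. Bubeck, B. Klartag, Y. T. Lee, Y. Li, and M. Sellke. Chasing nested convex bodies nearly optimally. In *ACM-SIAM Symposium on Discrete Algorithms*, 2020. arXiv:1811.00999.

[7] S. Bubeck, Y. T. Lee, Y. Li, and M. Sellke. Competitively chasing convex bodies. In *ACM Symposium on Theory of Computing*, 2019.

[8] N. Christianson. A linear lower bound for convex body chasing in every norm. arXiv:2610.32670, 2026.

[9] D. Dadush, A. Nikolov, K. Talwar, and N. Tomczak-Jaegermann. Balancing vectors in any norm. In *IEEE Symposium on Foundations of Computer Science*, 2018.

[10] T. Figiel and N. Tomczak-Jaegermann. Projections onto Hilbertian subspaces of Banach spaces. *Israel Journal of Mathematics*, 33:155–171, 1979.

[11] J. Friedman and N. Linial. On convex body chasing. *Discrete & Computational Geometry*, 9:293–321, 1993.

[12] H. Papazov. The role of dimension in the online chasing problem. arXiv:2307.09350, 2023.

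[13] F. Pasqualetti, R. Carli, and F. Bullo. Distributed estimation via iterative projections with application to power network monitoring. *Automatica*, 48(5):747–758, 2012. arXiv:1103.0579.

[14] G. Pisier. *The Volume of Convex Bodies and Banach Space Geometry*. Cambridge University Press, 1989.

[15] D. Sarkar and A. Chakrabartty. Nested convex-body chasing for online optimization with evolving feasible sets. arXiv:2608.29074, 2026.

[16] M. Sellke. Chasing convex bodies optimally. In *ACM-SIAM Symposium on Discrete Algorithms*, 2020. arXiv:1905.11968.
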